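# Sharp stability for positive discrepancy and MaxCut via nearly Boolean Gram matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yip, and independently Xu and Zhou, proved that an $n$-vertex graph which is $\varepsilon$-far from every Turán graph has positive discrepancy $\Omega_\varepsilon(n^{5/4})$. We determine the minimum up to an absolute constant: it is $\Theta(\varepsilon^{5/8}n^{5/4}+n)$ for $1/n\le\varepsilon\le\varepsilon_0$. We show that every graph at edit distance $D$ from a disjoint union of cliques has surplus $\Omega(D^{5/8})$, which is sharp. For $K_t$-free graphs we raise the surplus exponent from $0.614$ to more than $5/8$. We also obtain the bound $\Omega(N^{1/4})$ in Chowla's cosine problem. All these results follow from a dimension-free structure theorem for positive definite matrices that are close to their entrywise square.

## 1. Introduction

Let $G$ have $n$ vertices, $m$ edges, density $p=m/\binom n2$ and adjacency matrix $A$. Put
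$$\operatorname{sp}(G)=\operatorname{maxcut}(G)-\frac m2,\qquad \operatorname{disc}^+(G)=\max_{U}\Big(e(U)-p\tbinom{|U|}2\Big),\qquad \lambda(G)=-\lambda_{\min}(A).$$
A *cluster graph* is a vertex-disjoint union of cliques. Let $D(G)$ be the least number of edge additions and deletions that turn $G$ into a cluster graph. We say $G$ is *$\varepsilon$-far* from a family if at least $\varepsilon n^2$ edits are needed to reach it. Turán graphs include the empty and complete graphs.

Throughout, $\lesssim$, $\gtrsim$ and $O(\cdot)$ hide **absolute** constants. The norm $\|\cdot\|$ is the Euclidean (Frobenius) norm of a vector, matrix or tensor, and $\circ$ is the entrywise product.

### Previous results

**Stability.** Räty, Sudakov and Tomon [13] conjectured that $\operatorname{disc}^+(G)\ge c_\varepsilon n^{5/4}$ if $G$ is $\varepsilon$-far from all Turán graphs. After work of Jin, Milojević, Tomon and Zhang [11] and Janzer, Tomon and Yip [10], this was proved by Yip [16] and by Xu and Zhou [15]. For graphs $\varepsilon$-far from cluster graphs one likewise has $\operatorname{sp}\ge c_\varepsilon n^{5/4}$ [16] and $\lambda\ge c_\varepsilon n^{1/4}$ [15, 16].

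For $n$ large in terms of $\varepsilon$, the proofs in [15] give $c_\varepsilon$ of order $\varepsilon^{10}$ for the discrepancy and $\varepsilon^4$ for the eigenvalue. Yip also showed that $\lambda\le n^\gamma$, with $\gamma<1/4$ fixed and $n$ large, implies $D(G)\le n^{2-\alpha}$ for some $\alpha>0$. He notes that his method gives $\alpha=(1+o(1))(1-4\gamma)^2$ as $\gamma\to1/4$.

**Clique-free graphs.** For $K_t$-free graphs, Glock, Janzer and Sudakov [9] proved $\operatorname{sp}\ge c_tm^{1/2+3/(4t-2)}$, extending Alon's theorem [1] for $t=3$. For large $t$ the best bound is Yip's $m^{0.614-o(1)}$ [16], following exponents $0.51$ [11] and $0.55$ [10]. Yip identifies $5/8$ as a barrier for his method.

**Cosine sums.** After polynomial bounds in [4, 11, 16], the best bound in Chowla's problem is Shankar's $c(N/\log N)^{1/4}$ [14].

### New results

**Theorem 1.** *If $\varepsilon\ge1/n$ and $G$ is $\varepsilon$-far from all Turán graphs, then*
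$$\operatorname{disc}^+(G)\gtrsim \varepsilon^{5/8}n^{5/4}+n .$$

The term $n$ is due to Bollobás and Scott [5].

**Theorem 2.** *Every graph $G$ satisfies, with $\lambda=\lambda(G)$,*
$$\text{(a)}\quad \operatorname{sp}(G)\gtrsim D(G)^{5/8},\qquad\qquad \text{(b)}\quad D(G)\lesssim n\lambda^4+(n\lambda)^{3/2}.$$

Thus a graph that is $\varepsilon$-far from all cluster graphs has
$$\operatorname{sp}(G)\gtrsim\varepsilon^{5/8}n^{5/4}\quad(\varepsilon\ge n^{-2}),\qquad \lambda(G)\gtrsim(\varepsilon n)^{1/4}\quad(\varepsilon\ge n^{-1/5}).\tag{1}$$
For $1/5\le\gamma<1/4$, Yip's exponent $\alpha$ is therefore replaced by $1-4\gamma$, up to a constant factor in $D(G)$.

**Proposition 3.** *There are absolute constants $n_0,\varepsilon_0>0$ such that, for $n\ge n_0$ and $\varepsilon\le\varepsilon_0$, Theorem 1 and both bounds in (1) are sharp up to absolute constants throughout their stated ranges.*

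**Theorem 4.** *For $t\ge6$, every $K_t$-free graph with $m$ edges satisfies*
$$\operatorname{sp}(G)\gtrsim (m/t)^{\beta_t},\qquad \beta_t=\frac{5t-7}{8t-13}=\frac58+\frac{9}{8(8t-13)} .$$

This improves the exponents of both [9] and [16] for every $t\ge 6$.

**Theorem 5.** *Every set $X$ of $N\ge1$ positive integers satisfies $-\min_\theta\sum_{x\in X}\cos(x\theta)\gtrsim N^{1/4}$.*

We do not reach the conjectured exponents in the last two problems, which are above $3/4$ [2] and $1/2$ respectively. We do not claim that Theorem 2(b) is sharp when its second term dominates.

Our main tool is the following theorem.

**Theorem 6.** *Let $(v_x)_{x\in S}$ be finitely many linearly independent vectors with Gram matrix $K$, and let $\delta=\|K\circ K-K\|$. After adding orthogonal directions to the ambient space, there are orthonormal vectors $u_1,\dots,u_k$, with $k\ge0$, for which the following holds. Put*
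$$f_i(x)=\langle u_i,v_x\rangle,\qquad C_i=\{x\in S:f_i(x)\ge 3/4\},\qquad M=\sum_i \mathbf 1_{C_i}\mathbf 1_{C_i}^{T}.$$
*Then:*

*(a) $\|K-M\|\lesssim\delta$;*

*(b) $\sum_i|C_i|\,\|f_i-\mathbf 1_{C_i}\|^2\lesssim\delta^2$;*

*(c) every permutation of $S$ that preserves $K$ permutes the sets $C_i$.*

By Bessel's inequality,
$$\text{each $x$ lies in at most $2\|v_x\|^2$ of the sets $C_i$.}\tag{2}$$

The idea of combining $A\circ A=A$ with positivity is central to [11, 16], where it yields recursions for eigenvalues. We use it to build an approximately associative product on the span of the $v_x$, whose idempotents give the $u_i$. The exact correspondence between associativity and orthogonal decomposability of tensors appears in [6]. To make our product bounded we use an operator inequality of Lin, Kim and Hsieh [12], which we reprove in the form needed.

## 2. Proof of Theorem 6

We may assume that $v_x=K^{1/2}e_x$, where $(e_x)$ is the standard basis of $H=\mathbb R^S$. Write $\alpha\approx\beta$ if $\|\alpha-\beta\|\lesssim\delta$. We call the factors of a tensor product *legs*. Applying a linear map of operator norm $O(1)$ to some legs preserves $\approx$. When convenient, we regard elements of $H^{\otimes3}$ as maps $H\to H^{\otimes2}$, and elements of $H^{\otimes4}$ as operators on $H^{\otimes 2}$.

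We use two standard facts.

* **(F1)** If $P,Q$ are commuting positive semidefinite operators and $P\xi\approx Q\xi$, then $P^{1/2}Q^{1/2}\xi\approx P\xi$. This follows from $|\sqrt{ab}-a|\le|a-b|$ in a common eigenbasis.
* **(F2)** (Araki–Yamagami [3].) For matrices $P,Q$ of the same shape, $\big\||P|-|Q|\big\|\le\sqrt2\,\|P-Q\|$, where $|P|=(P^*P)^{1/2}$.

### Step 1. Moment tensors

Let $K_2=K\circ K$, and let $T_3=\sum_xv_x^{\otimes3}$ and $T_4=\sum_xv_x^{\otimes4}$. Both tensors are symmetric. Define $U:H\to H^{\otimes2}$ by $Ue_x=v_x\otimes v_x$. Since $U^*U=K_2$ is positive definite, $U=WK_2^{1/2}$ for an isometry $W$. Thus
$$T_3=WK_2^{1/2}K^{1/2},\qquad T_4=WK_2W^* .$$
Apply (F1) to left multiplication by $K_2$ and right multiplication by $K$, with $\xi=I$. This gives $T_3\approx WK_2\approx WK$.

Write $T_3=V\Sigma$, where $\Sigma=|T_3|$ is positive definite and $V$ is an isometry. Put $X=|T_3^*|=V\Sigma V^*$. Since $|WK|=K$ and $|(WK_2)^*|=T_4$, (F2) gives
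$$\Sigma\approx K,\qquad X\approx T_4 .\tag{3}$$

### Step 2. The legs of $T_3$ lie at the same spectral scale

Let $t_{ijk}$ be the entries of $T_3$ in an orthonormal eigenbasis of $\Sigma$, with eigenvalues $\sigma_i>0$. Put $z_{ij}=(\sigma_j^2-\sigma_i^2)/(\sigma_i^2+\sigma_j^2)$.

**Lemma 7.** $\sum_{i,j,k}z_{ij}^2t_{ijk}^2\lesssim\delta^2$.

*Proof.* The operator $X$ commutes with the swap of the two legs of $H^{\otimes2}$. By symmetry of $T_3$, the partial trace of $X^2=T_3T_3^*$ over either leg is $\Sigma^2$. On $H^{\otimes3}$ define positive semidefinite operators
$$a_1=\Sigma_1^{-1}X_{23},\qquad a_2=\Sigma_2^{-1}X_{13},\qquad a_3=\Sigma_3^{-1}X_{12},$$
where the subscripts on $\Sigma$ and $X$ indicate the legs acted on.

We first show that $\|a_3a_1\|_{\rm op}\le1$; this is the inequality of [12]. With matrix units $E_{ij}$, write
$$X_{12}\Sigma_1^{-1}=\sum_{i,j}P_{ij}\otimes E_{ij}\otimes I,\qquad \Sigma_3^{-1}X_{23}=\sum_{j,k}I\otimes E_{jk}\otimes Q_{jk}.$$
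Their product is $a_3a_1$. The partial trace identity says that $\sum P_{ij}^*P_{ij}=\sum Q_{jk}Q_{jk}^*=I$. Let $\xi,\xi'\in H^{\otimes3}$ have slices $\xi_i,\xi'_k$ along the middle leg. By Cauchy–Schwarz,
$$\langle\xi,a_3a_1\xi'\rangle=\sum_{i,j,k}\big\langle(I\otimes Q_{jk}^*)\xi_i,\ (P_{ij}\otimes I)\xi'_k\big\rangle\le\|\xi\|\|\xi'\| ,$$
as claimed.

Hence $a_1(I+a_3^2)a_1\preceq I+a_1^2$, so $(I+a_3^2)^{1/2}a_1(I+a_1^2)^{-1/2}$ is a contraction. Its adjoint is also a contraction, which gives
$$a_1^2(I+a_1^2)^{-1}\preceq(I+a_3^2)^{-1}.$$
Set $Z_r=(I-a_r^2)(I+a_r^2)^{-1}$, a self-adjoint contraction. The last inequality says that $Z_1+Z_3\succeq0$. Permuting the legs, we get $0\preceq Z_r+Z_s\preceq2I$ for all $r\ne s$.

Let these operators act on the first three legs of $H^{\otimes4}$. By symmetry, $\zeta=\langle T_4,Z_rT_4\rangle$ does not depend on $r$. Thus $\|(Z_r+Z_s)T_4\|^2\le4\zeta$ for $r\neq s$. Since $2Z_3=(Z_1+Z_3)+(Z_2+Z_3)-(Z_1+Z_2)$, we obtain
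$$\|Z_3T_4\|\le3\sqrt\zeta .$$

As a tensor, $X=(V\otimes I\otimes I)T_3$. Since $XV=V\Sigma$, we have $Z_3X=(V\otimes I\otimes I)T'$, where $T'$ has entries $z_{ij}t_{ijk}$. Therefore
$$\|Z_3X\|^2=\sum z_{ij}^2t_{ijk}^2,\qquad \langle X,Z_3X\rangle=\sum z_{ij}t_{ijk}^2=0,$$
the last equality because $z_{ij}=-z_{ji}$. With $E=T_4-X$,
$$0=\zeta-2\langle E,Z_3T_4\rangle+\langle E,Z_3E\rangle\ge\zeta-6\|E\|\sqrt\zeta-\|E\|^2 .$$
So $\sqrt\zeta\le7\|E\|$, and $\|Z_3X\|\le22\|E\|\lesssim\delta$ by (3). ∎

### Step 3. A bounded product

Let $\ell_i=\lfloor\log_2\sigma_i\rfloor$. Define a symmetric tensor $\mu$ by
$$\mu_{ijk}=\begin{cases}t_{ijk}(\sigma_i\sigma_j\sigma_k)^{-1/3}&\text{if $\ell_i,\ell_j,\ell_k$ pairwise differ by at most 1,}\\ 0&\text{otherwise.}\end{cases}$$
Write $\Delta$ for $\mu$ regarded as a map $H\to H^{\otimes2}$. If $\Pi_\ell$ is the spectral projection of $\Sigma$ onto $[2^\ell,2^{\ell+1})$, then
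$$\Delta=\sum_{(a,b)}\sum_\ell\big(\Pi_{\ell+a}\Sigma^{-1/3}\otimes\Pi_{\ell+b}\Sigma^{-1/3}\big)V\Sigma^{2/3}\Pi_\ell ,\tag{4}$$
where $(a,b)$ runs over the seven pairs in $\{-1,0,1\}^2$ with $|a-b|\le1$. For fixed $(a,b)$, the summands are supported on mutually orthogonal subspaces, have mutually orthogonal ranges, and have operator norm at most $2^{4/3}$. Hence $\|\Delta\|_{\rm op}\le18$.

We also have
$$|\sigma_k\mu_{ijk}-t_{ijk}|\lesssim(|z_{ij}|+|z_{ik}|+|z_{jk}|)\,|t_{ijk}| .$$
Indeed, in the first case of the definition all ratios of $\sigma_i,\sigma_j,\sigma_k$ lie in $[1/4,4]$, where $|z_{ij}|$ is comparable to $|\log(\sigma_i/\sigma_j)|$. In the second case one of the three $|z|$'s is at least $3/5$. Lemma 7 now gives $\Delta\Sigma\approx T_3$, and so
$$\Delta K\approx T_3\approx WK.\tag{5}$$

Define a commutative product on $H$ by $a*b=\Delta^*(a\otimes b)$. Then $\|a*b\|\le18\|a\|\|b\|$, and $\langle a*b,c\rangle$ is symmetric in $a,b,c$.

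### Step 4. The products $v_x*v_y$

Put $w_{xy}=v_x*v_y$. For $w\in H$ define
$$\operatorname{def}(w)=\|\Delta w-w\otimes w\|+\big|\|w\|^2-\|w\|\big| .$$

**Lemma 8.** *We have $\sum_{x,y}\operatorname{def}(w_{xy})^2\lesssim\delta^2$ and $T_4\approx\sum_{x,y}e_x\otimes e_y\otimes w_{xy}\otimes w_{xy}$.*

*Proof.* Let $B_1=I$ and $B_{k+1}=(I^{\otimes(k-1)}\otimes\Delta)B_k$, so that $B_k:H\to H^{\otimes k}$. For $2\le k\le 6$ put $\psi_k=(I\otimes B_{k-1})K$, regarding $K$ as an element of $H^{\otimes2}$. Thus $\psi_{k+1}$ is obtained by applying $\Delta$ to the last leg of $\psi_k$. Call a tensor *almost symmetric* if every permutation of its legs changes it by $O(\delta)$. We show that each $\psi_k$ is almost symmetric.

By (5), applying $\Delta$ or $W$ to either leg of $K$ gives a tensor $\approx T_3$. Hence $\psi_3\approx T_3$, and
$$(I\otimes I\otimes\Delta)T_3\approx(\Delta\otimes\Delta)K\approx(W\otimes W)K\approx(W\otimes W)K_2=T_4 .$$
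So $\psi_4\approx T_4$. Now let $k\in\{4,5\}$ and suppose that $\psi_{k-1}$ and $\psi_k$ are almost symmetric. Then $\psi_{k+1}$ is almost symmetric in its first $k-1$ legs. It is also almost symmetric in its last three legs, because
$$\psi_{k+1}=(I^{\otimes(k-2)}\otimes B_3)\psi_{k-1}\approx(B_{k-2}\otimes B_3)K=(B_{k-2}\otimes I^{\otimes3})\psi_4 .$$
These two groups of permutations generate the full symmetric group, so $\psi_{k+1}$ is almost symmetric.

By (5), applying $W$ or $\Delta$ to the first leg of $\psi_k$ gives the same tensor up to $O(\delta)$. Almost symmetry then shows that, for $k\le5$,
$$\text{applying $\Delta$ or $W$ to any one leg of $\psi_k$ gives a tensor }\approx\psi_{k+1}.\tag{6}$$

Consider
$$\Omega_1=\sum_{x,y} e_x\otimes e_y\otimes w_{xy},\qquad \Omega_2=\sum_{x,y} e_x\otimes e_y\otimes w_{xy}\otimes w_{xy}.$$
We have $\Omega_1=(K^{1/2}\otimes K^{1/2}\otimes I)\mu$. By (5) and symmetry, applying $K$ to any leg of $\mu$ gives a tensor $\approx T_3$. So (F1) yields $\Omega_1\approx\psi_3$.

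Next define $\nu\in(H\otimes H)^{\otimes3}$ by $\nu_{(ii')(jj')(kk')}=\mu_{ijk}\mu_{i'j'k'}$. Since $U^*=W^*T_4^{1/2}$,
$$\Omega_2=(U^*\otimes U^*\otimes I)\nu=(W^*\otimes W^*\otimes I)(T_4^{1/2}\otimes T_4^{1/2}\otimes I)\nu ,$$
where $I$ is now the identity of $H\otimes H$. Applying the operator $T_4$ to one double leg of $\nu$ gives, up to the order of the legs, the tensor obtained by applying $\Delta$ to two legs of $T_4$. By (6) this is $\approx\psi_6$. Using (F1) and then (6),
$$(T_4^{1/2}\otimes T_4^{1/2}\otimes I)\nu\approx\psi_6\approx(W\otimes W\otimes I)\psi_4 .$$
As $W^*W=I$, we get $\Omega_2\approx\psi_4\approx T_4$.

By (6) again, applying $\Delta$ or $W$ to the last leg of $\Omega_1$ gives a tensor $\approx\Omega_2$. That is,
$$\sum_{x,y}\Big(\|\Delta w_{xy}-w_{xy}^{\otimes2}\|^2+\|Ww_{xy}-w_{xy}^{\otimes2}\|^2\Big)\lesssim\delta^2 .$$
Finally, $\big|\|w\|-\|w\|^2\big|\le\|Ww-w^{\otimes2}\|$ because $W$ is an isometry. ∎

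### Step 5. Rounding to an orthonormal system

Fix a small absolute constant $\eta>0$, and let
$$\mathcal P=\{p\in H:\ p*p=p,\ \|p\|\ge1/2,\ \operatorname{def}(p)\le\eta\}.$$

**Lemma 9.** *The set $\mathcal P$ is finite. There are orthonormal vectors $(u_p)_{p\in\mathcal P}$ in $H'=H\oplus\mathbb R^{\mathcal P}$ such that, with $\mathcal D=\operatorname{span}\{u_p\otimes u_p\}$, every $w\in H$ satisfies $\operatorname{dist}(w\otimes w,\mathcal D)\lesssim\operatorname{def}(w)$.*

*Proof.* For $p\in\mathcal P$ we have $\big|\|p\|-1\big|\le2\operatorname{def}(p)$. Put $R_p=\Delta p-p\otimes p$, so that $p*h=\langle p,h\rangle p+R_ph$.

*Distinct elements of $\mathcal P$ are nearly orthogonal.* For $p,q\in\mathcal P$,
$$\langle p,q\rangle=\langle p,q*q\rangle=\langle p,q\rangle^2+\langle R_p,q\otimes q\rangle.\tag{7}$$
Suppose $\langle p,q\rangle>1/2$. Then (7) gives $\langle p,q\rangle=1+O(\eta)$, so $h=q-p$ has norm $O(\sqrt\eta)$. Expanding $q*q=q$ gives
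$$h-2\langle p,h\rangle p=2R_ph+h*h .$$
The left side has norm $(1+O(\eta))\|h\|$ and the right side has norm $O(\sqrt\eta)\|h\|$. Hence $h=0$.

So distinct $p,q$ have $\langle p,q\rangle\le1/2$. In particular $\mathcal P$ is bounded and separated, hence finite. Moreover (7) gives $|\langle p,q\rangle|\le2|\langle R_p,q\otimes q\rangle|$ for $p\neq q$.

Let $\beta=\max_p\sum_{q\ne p}\langle p,q\rangle^2$. By its row sums, the Gram matrix of the vectors $q\otimes q$ has operator norm at most $2+\beta$. Therefore
$$\sum_{q\ne p}\langle p,q\rangle^2\le4(2+\beta)\|R_p\|^2 .$$
For small $\eta$ this forces $\beta\le1$. Hence the Gram matrix $\Gamma$ of $\mathcal P$ satisfies $\|(\Gamma-I)e_p\|\lesssim\operatorname{def}(p)$ for each $p$.

*Orthonormalisation.* Write the map $\mathbb R^{\mathcal P}\to H$, $e_p\mapsto p$, in polar form $J_0\Gamma^{1/2}$, where $J_0$ is the partial isometry with kernel $\ker\Gamma$. Let $J_1$ be the orthogonal projection onto $\ker\Gamma$. Then $J_0\oplus J_1:\mathbb R^{\mathcal P}\to H'$ is an isometry taking $\Gamma^{1/2}e_p$ to $p$. Define $u_p=J_0e_p\oplus J_1e_p$. These vectors are orthonormal, and
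$$\|p-u_p\|=\|(\Gamma^{1/2}-I)e_p\|\le\|(\Gamma-I)e_p\|\lesssim\operatorname{def}(p).\tag{8}$$

*Finding an idempotent near $w$.* Let $\eta'>0$ be an absolute constant much smaller than $\eta$. If $\|w\|\le1/2$ or $\operatorname{def}(w)\ge\eta'$, then $\|w\|^2\lesssim\operatorname{def}(w)$ and we are done.

Otherwise put $w_0=w/\|w\|$, so that $\|w-w_0\|\le2\operatorname{def}(w)$. The function $\operatorname{def}$ is $O(1)$-Lipschitz on the ball of radius 2, so $r:=\operatorname{def}(w_0)\lesssim\operatorname{def}(w)$. Maximise $F(g)=\langle g*g,g\rangle$ over the spherical cap
$$g=\sqrt{1-\|h\|^2}\,w_0+h,\qquad h\perp w_0,\quad\|h\|\le1/100 .$$
Expanding $F(g)$ and using $\|\Delta w_0-w_0\otimes w_0\|=r$, we find at the maximum that
$$0\le F(g)-F(w_0)\le3r\|h\|-(1-4r-18\|h\|)\|h\|^2 .$$
Thus $\|h\|\le4r<1/100$. So $g$ is a critical point of $F$ on the sphere, which means that $g*g=F(g)g$. Also $F(g)=1+O(r)$.

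The vector $p=g/F(g)$ therefore satisfies $p*p=p$, $\|p-w\|\lesssim\operatorname{def}(w)$ and $\operatorname{def}(p)\lesssim\operatorname{def}(w)$. By the choice of $\eta'$, it lies in $\mathcal P$. Now (8) gives $\|w-u_p\|\lesssim\operatorname{def}(w)$, and hence $\|w^{\otimes2}-u_p^{\otimes2}\|\lesssim\operatorname{def}(w)$. ∎

### Step 6. From vectors to sets

Extend $(u_p)$ to an orthonormal basis $(u_i)$ of $H'$. Put $f_i(x)=\langle u_i,v_x\rangle$ and $F_i=f_if_i^T$, so that $K=\sum_iF_i$. Replace $u_p$ by $-u_p$ whenever $\sum_xf_p(x)^3<0$; this changes neither $F_p$ nor $\mathcal D$. Let $\mathcal N$ be the set of index pairs not of the form $(p,p)$ with $p\in\mathcal P$, and put
$$Q_p=F_p\circ F_p,\qquad N=K_2-\sum_{p\in\mathcal P}Q_p=\sum_{(i,j)\in\mathcal N}F_i\circ F_j .$$
All these matrices are positive semidefinite, so their pairwise inner products are nonnegative. In the basis $(u_i)$,
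$$\langle F_i\circ F_j,F_k\circ F_l\rangle=(T_4)_{ijkl}^2,\qquad\langle F_i\circ F_j,F_k\rangle=(T_3)_{ijk}^2 .$$

Lemmas 8 and 9 show that $T_4$ is within $O(\delta)$ of $H'\otimes H'\otimes\mathcal D$. This says exactly that $\langle N,K_2\rangle\lesssim\delta^2$. Consequently
$$\sum_{p\ne q}\langle Q_p,Q_q\rangle=\sum_{p\neq q}\|F_p\circ F_q\|^2\le\|N\|^2\le\langle N,K_2\rangle\lesssim\delta^2,\tag{9}$$
and $\langle N,K\rangle\le\langle N,K_2\rangle+\delta\|N\|\lesssim\delta^2$.

A triple $(i,j,k)$ not of the form $(p,p,p)$ has $(i,j)\in\mathcal N$ or $(j,k)\in\mathcal N$. Hence $\langle K_2,K\rangle\le\sum_p\langle Q_p,F_p\rangle+2\langle N,K\rangle$. Also $\sum_p\|Q_p\|^2\le\|K_2\|^2$ and $\sum_p\|F_p\|^2\le\|K\|^2$. Together these give
$$\sum_p\|Q_p-F_p\|^2\le\|K_2-K\|^2+4\langle N,K\rangle\lesssim\delta^2.\tag{10}$$

Fix $p$, and write $f=f_p$, $C=C_p=\{x:f(x)\ge3/4\}$ and $m_j=\sum_xf(x)^j$. Since $m_3\ge0$,
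$$\|Q_p-F_p\|^2=m_4^2-2m_3^2+m_2^2\ge\tfrac12(m_2+m_4+2m_3)(m_2+m_4-2m_3)\ge\tfrac12m_4\|f-f^2\|^2 .$$
We have $|C|\le4m_4$. Pointwise, $|f-\mathbf 1_C|\le4|f-f^2|$, and so $|f^2-\mathbf 1_C|\le5|f-f^2|$. Part (b) now follows from (10).

The matrix $E_p=Q_p-\mathbf 1_C\mathbf 1_C^T$ satisfies
$$\|E_p\|\le(\|f^2\|+\|\mathbf 1_C\|)\,\|f^2-\mathbf 1_C\|\lesssim\|Q_p-F_p\| .$$
Each entry of $E_p$ is at most the corresponding entry of $4Q_p$ in absolute value. By (9) and (10),
$$\Big\|\sum_pE_p\Big\|^2\le\sum_p\|E_p\|^2+16\sum_{p\ne q}\langle Q_p,Q_q\rangle\lesssim\delta^2 .$$
Since $K\approx K_2\approx\sum_pQ_p$, this proves (a) for the system $(u_p)_{p\in\mathcal P}$.

For (c), let $\pi$ be a permutation matrix commuting with $K$. Then $\pi v_x=v_{\pi(x)}$. So $\pi$ preserves $T_3$, commutes with $\Sigma$, and preserves $\mu$ by (4). It therefore permutes $\mathcal P$, and uniqueness of the polar decomposition gives $J_0e_{\pi p}=\pi J_0e_p$. Hence $f_{\pi p}(\pi(x))=f_p(x)$, both before and after the sign changes. This completes the proof of Theorem 6. ∎

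## 3. Editing to a cluster graph

Call numbers $(L_x)_{x\in V(G)}$ *admissible* if all $L_x\ge1$ and $K=A+\operatorname{diag}(L_x)$ is positive definite. We then write $K$ as the Gram matrix of vectors $v_x$ and put $\Lambda=\sum_xL_x$. For a vertex set $S$, the principal submatrix $K_S$ satisfies
$$\|K_S\circ K_S-K_S\|^2\le\sum_{x\in S}L_x^4,\qquad\|K_S\|=\Big\|\sum_{x\in S}v_x\otimes v_x\Big\|.\tag{11}$$

**Proposition 10.** *For admissible $(L_x)$ and any $Y\subseteq V(G)$,*
$$D(G)\lesssim\Phi:=\sum_{x\notin Y}L_x^4+|Y|^2+\Lambda^{3/2}.$$

*Proof.* At most $\sqrt\Lambda$ vertices have $L_x>\sqrt\Lambda$. Isolating them costs at most $n\sqrt\Lambda\le\Lambda^{3/2}$ edits. We discard them, keeping the value of $\Lambda$. Now $\sum L_x\le\Lambda$ and $\sum L_x^2\le\Lambda^{3/2}$.

Apply Theorem 6 to $S=V(G)\setminus Y$, for which $\delta^2\le\Phi$. Extend $f_i(x)=\langle u_i,v_x\rangle$, the sets $C_i=\{f_i\ge3/4\}$ and the matrix $M$ to all vertices. Bessel's inequality still gives (2), so $\sum_i|C_i|\le2\Lambda$.

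*The sets overlap little.* Let $i\ne j$. Put $w=\sum_{x\in C_i\cap C_j}v_x/L_x$ and $\omega=\sum_{x\in C_i\cap C_j}1/L_x$. Then
$$\tfrac98\omega^2\le\langle w,u_i\rangle^2+\langle w,u_j\rangle^2\le\|w\|^2\le\omega^2+\omega ,$$
so $\omega\le8$.

Assign each vertex $x$ lying in some set to a largest set $C_{i(x)}$ containing it. Let $P_i\subseteq C_i$ consist of the vertices assigned to $C_i$. Let $d_x$ be the total size of the sets containing $x$ other than $C_{i(x)}$, with $d_x=0$ if $x$ is unassigned. Because a largest set was omitted,
$$d_x^2\le\sum_{i\ne j:\ x\in C_i\cap C_j}|C_i||C_j| .$$
Hence $\sum_xd_x^2/L_x\le8(2\Lambda)^2$. By Cauchy–Schwarz,
$$R:=\sum_i|C_i||C_i\setminus P_i|=\sum_xd_x\le6\Lambda^{3/2}.$$

Let $B=\sum_i\mathbf 1_{P_i}\mathbf 1_{P_i}^T$. Off the diagonal, this is the adjacency matrix of a cluster graph. We count the pairs on which it differs from $A$. There are at most $|Y|^2$ pairs inside $Y$.

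*Pairs inside $S$.* The matrix $M-B$ has nonnegative integer entries, with sum $\sum_i(|C_i|^2-|P_i|^2)\le2R$. By Theorem 6(a), $A$ and $M$ differ on $O(\Phi)$ pairs in $S$. So $A$ and $B$ differ on $O(\Phi)$ pairs in $S$. Including the diagonal, we get $\|K_S-B_S\|^2\lesssim\Phi$.

*Pairs between $S$ and $Y$.* For $x\in S$ put $b_x=u_{i(x)}$, or $b_x=0$ if $x$ is unassigned. Put $r_x=v_x-b_x$. Then $\langle b_x,b_{x'}\rangle=B_{xx'}$. Define an $S\times S$ matrix $E$ by $E_{xx'}=\langle b_x,v_{x'}\rangle-B_{xx'}$. By Theorem 6(b),
$$\|E\|^2=\sum_i|P_i\cap S|\sum_{x'\in S}\big(f_i(x')-\mathbf 1_{P_i}(x')\big)^2\lesssim\delta^2+R\lesssim\Phi .$$
The Gram matrix of the $r_x$ is $K_S-B_S-E-E^T$, so its squared norm is $O(\Phi)$. Also $\|K_Y\|^2\le|Y|^2+\Lambda^{3/2}\le\Phi$. Thus
$$\sum_{x\in S,\,y\in Y}\langle r_x,v_y\rangle^2=\Big\langle\sum_{x\in S}r_x\otimes r_x,\ \sum_{y\in Y}v_y\otimes v_y\Big\rangle\lesssim\Phi .$$
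So all but $O(\Phi)$ pairs in $S\times Y$ satisfy $|A_{xy}-\langle b_x,v_y\rangle|<1/4$. For such a pair, $A_{xy}=1$ exactly when $x$ is assigned and $y\in C_{i(x)}$. This agrees with $B_{xy}$ unless $y\in C_{i(x)}\setminus P_{i(x)}$, which happens for at most $R$ pairs. ∎

**Proof of Theorem 2(b).** We may assume that $G$ has an edge, so $\lambda\ge1$. Apply Proposition 10 with $L_x=\lambda+1\le2\lambda$ and $Y=\emptyset$. ∎

## 4. The surplus

Edwards' bound [8] states that a connected graph on $k$ vertices has surplus at least $(k-1)/4$. So a graph without isolated vertices has $n\le8\operatorname{sp}(G)$. Since $z^TAz$ is affine in each coordinate of $z$,
$$\min_{z\in[-1,1]^n}z^TAz=-4\operatorname{sp}(G).\tag{12}$$
The next lemma is a smooth variant of the passage from eigenvalues to surplus in [10].

**Lemma 11.** *Let $G$ have no isolated vertices, let $s=8\operatorname{sp}(G)$, and let $1\le\tau\le s$. There are numbers $q_x\ge0$ with $\sum q_x\le s/\tau$, and admissible $(L_x)$, such that*
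$$L_x\lesssim1+\tau(q_x^{0.99}+q_x^{1.01}),\qquad\Lambda\lesssim s^{1.01},\qquad\sum_{x:\,q_x\le1}L_x^4\lesssim s\tau^3 .$$

*Proof.* Let $\phi(y)=\tan^{200}(\pi y/2)$ on $(-1,1)$. Differentiating twice gives $0\le\phi''\lesssim\phi^{0.99}+\phi^{1.01}$. The function $z^TAz+\tau\sum_x\phi(z_x)$ vanishes at $0$ and tends to infinity at the boundary of $(-1,1)^n$. Let $z$ be a minimiser, and put
$$q_x=\phi(z_x),\qquad L_x=1+\tfrac\tau2\phi''(z_x).$$
The minimum is at most $0$, so (12) gives $\sum q_x\le h:=s/\tau$. The Hessian $2A+\tau\operatorname{diag}(\phi''(z_x))$ is positive semidefinite, so $(L_x)$ is admissible. The first bound is immediate.

Since $n\le s$ and $1\le h\le s$,
$$\Lambda\lesssim n+\tau(n^{0.01}h^{0.99}+h^{1.01})\lesssim s^{1.01}.$$
If $q_x\le1$ then $L_x^4\lesssim1+\tau^4q_x$, which gives the last bound. ∎

**Proof of Theorem 2(a).** We may assume that $G$ has an edge. Deleting isolated vertices changes neither $\operatorname{sp}(G)$ nor $D(G)$. Apply Lemma 11 with $\tau=s^{1/5}$, and let $Y=\{x:q_x>1\}$, so that $|Y|\le s^{4/5}$. Proposition 10 gives
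$$D(G)\lesssim s\tau^3+|Y|^2+s^{1.515}\lesssim s^{8/5}.\qquad∎$$

## 5. Positive discrepancy

A cluster graph is *balanced* if its clique sizes differ by at most one. These graphs are the complements of Turán graphs.

**Lemma 12.** *Let a cluster graph have clique sizes $s_i$, let $a\ge1$ be an integer, and put $\Theta=\sum_is_i|s_i-a|$. Then $O(\Theta)$ edits make it balanced.*

*Proof.* If $\Theta\ge na/8$, then $\sum s_i^2\le\Theta+na\le9\Theta$, and we delete all edges.

Otherwise call a clique *good* if $|s_i-a|\le a/2$. Suppose there are $k$ good cliques and $b$ vertices outside them. Then
$$|n-ka|\le b+\sum_{i\text{ good}}|s_i-a|\le2\Theta/a<n/4 .$$
So $k\ge1$ and $n/k\le4a/3$. Delete the edges of the cliques that are not good, at cost at most $\Theta+ab\le3\Theta$.

Give the good cliques target sizes $n_i\in\{\lfloor n/k\rfloor,\lceil n/k\rceil\}$ with sum $n$. Then $n_i\le2a$. Since $a$ is an integer, $\sum|n_i-a|=|n-ka|$, and therefore $\sum|n_i-s_i|\le4\Theta/a$. We reach the target sizes by moving at most $4\Theta/a$ vertices, at cost $O(a)$ each. ∎

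**Proof of Theorem 1.** Put $\sigma=\operatorname{disc}^+(G)$. Bollobás and Scott [5] proved that
$$\operatorname{disc}^+(G)\operatorname{disc}^+(\overline G)\gtrsim p(1-p)n^3\qquad\text{whenever }p(1-p)\ge1/n .$$
The condition holds here, since both $G$ and $\overline G$ have at least $\varepsilon n^2\ge n$ edges. Trivially $\operatorname{disc}^+(\overline G)\le\min(p,1-p)n^2$. Hence $\sigma\gtrsim n$.

We next recall two estimates from [10] and [15]. Let $J$ be the all-ones matrix and $E=A-p(J-I)$. Then $\mathbf 1^TE\mathbf 1=0$, and by multilinearity $y^TEy\le2\sigma$ on $[0,1]^n$. Taking $y=(\mathbf 1\pm z)/2$ gives
$$z^TEz+2|z^TE\mathbf 1|\le8\sigma\qquad(z\in[-1,1]^n).$$
The adjacency matrix of $\overline G$ is $(1-p)(J-I)-E$, so (12) gives $\operatorname{sp}(\overline G)\le2\sigma+n/4\lesssim\sigma$.

Let $d$ be the average degree of $\overline G$, and put $\iota=\sum_x|\deg_{\overline G}(x)-d|=\sum_x|(E\mathbf 1)_x|$. Taking $z=\iota n^{-2}\operatorname{sign}(E\mathbf 1)$ gives $\iota^2\le8\sigma n^2$. So $\iota\lesssim\sigma^{3/2}$.

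By Theorem 2(a), $D(\overline G)\lesssim\sigma^{8/5}$. Apply Lemma 12 to a cluster graph nearest to $\overline G$, with $a$ an integer nearest to $d+1$. Each edit changes two degrees by one, so
$$\Theta\le2D(\overline G)+\iota+n\lesssim\sigma^{8/5}.$$
Thus $G$ is within $O(\sigma^{8/5})$ edits of a Turán graph, and $\varepsilon n^2\lesssim\sigma^{8/5}$. ∎

## 6. Clique-free graphs

**Lemma 13.** *Let $G$ be $K_t$-free, where $t\ge3$, and put $\kappa=1/(t-1)$.*

*(a) If $(L_x)$ is admissible, then $m\lesssim t\sum_xL_x^4$. In particular, $G$ has average degree $O(t\lambda(G)^4)$.*

*(b) If $L>0$ and $\lambda(G)\le L$, then $m\le4n^{2-\kappa}L^\kappa$.*

*Proof.* (a) Apply Theorem 6 to all vertices. By Turán's theorem, $C_i$ contains at least $|C_i|^2/t-|C_i|$ ordered pairs of distinct non-adjacent vertices. Such a pair $(x,y)$ lies in $M_{xy}\le(K-M)_{xy}^2$ of the sets. By (2) and (11),
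$$\sum_i|C_i|^2\le t\big(\|K-M\|^2+2\Lambda\big)\lesssim t\sum_xL_x^4 .$$
Every edge either lies in some $C_i$ or has $(K-M)_{xy}=1$. Hence
$$2m\le\sum_i|C_i|^2+\|K-M\|^2,\tag{13}$$
which proves (a).

(b) Assume $m>0$. Pass to an induced subgraph of maximum average degree $d\ge 2m/n$, on $n'$ vertices. Its minimum degree is at least $d/2$. Let $v_x$ be Gram vectors for its matrix $A+LI$, and let $w=\sum v_x$. Then $\|w\|^2=n'(d+L)$ and $\langle w,v_x\rangle\ge(d+L)/2$. With $\rho=d/(8n')$, Cauchy–Schwarz gives, for every vertex set $U$,
$$2e(U)+L|U|=\Big\|\sum_{x\in U}v_x\Big\|^2\ge2\rho|U|^2 .$$
So if $|U|\ge L/\rho$, some vertex of $U$ has at least $\rho|U|$ neighbours in $U$. If $n'\rho^{t-1}\ge L$, we could pass to such a neighbourhood $t-1$ times and find a $K_t$. Hence $\rho<(L/n')^\kappa$, so $d\le8n^{1-\kappa}L^\kappa$. ∎

**Proof of Theorem 4.** Assume $m>0$ and delete isolated vertices. Apply Lemma 11 with $\tau=s^{(t-2)/(5t-7)}$, and put $h=s/\tau$. This choice gives
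$$\Psi:=s^{1/\beta_t}=s\tau^3=h^{2-\kappa}\tau^\kappa .$$
Since $t\ge6$, we have $1/\beta_t\ge35/23>1.52$. Therefore $\Lambda^{3/2}\log^2(2s)\lesssim\Psi$.

Delete the vertices with $L_x>\sqrt\Lambda$, losing at most $\Lambda^{3/2}$ edges. The remaining set $S$ has $\sum_{x\in S}L_x^2\le\Lambda^{3/2}$. Partition it into $S_0=\{x:q_x\le1\}$ and $S_j=\{x:2^{j-1}<q_x\le2^j\}$ for $1\le j\le1+\log_2s$.

Lemma 13(a) gives $e(S_0)\lesssim t\Psi$. For $j\ge1$ we have $|S_j|\le2^{1-j}h$ and $\lambda(G[S_j])\lesssim2^{1.01j}\tau$. Since $\kappa\le1/5$, Lemma 13(b) gives
$$e(S_j)\lesssim2^{-j(2-2.01\kappa)}\Psi\le2^{-j}\Psi .$$
By (11) and the triangle inequality,
$$\sqrt{2e(S)}\le\|K_S\|\le\sum_j\|K_{S_j}\|\le\sum_j\sqrt{2e(S_j)+\Lambda^{3/2}}\lesssim\sqrt{t\Psi}.$$
Hence $m\lesssim t\,s^{1/\beta_t}$. ∎

## 7. Cosine sums

**Proof of Theorem 5.** Let $c=-\min_\theta\sum_{x\in X}\cos(x\theta)$. For a large prime $n$, let $G$ be the Cayley graph of $\mathbb Z/n\mathbb Z$ generated by $X\cup(-X)$. It is $2N$-regular, and its eigenvalues are $2\sum_{x\in X}\cos(2\pi xj/n)$. Thus $1\le\lambda(G)\le2c$, and the constant weights $L=2c+1\le4c$ are admissible.

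Theorem 6 gives a translation-invariant family of sets $C_i$ with $\|K-M\|^2\lesssim nL^4$. No $C_i$ is the whole group when $n$ is large, since that would give $\|K-M\|^2\ge n(n-1-2N)$.

As $n$ is prime, each nonempty $C_i$ has $n$ distinct translates, and exactly $|C_i|$ of them contain $0$. So (2) gives $|C_i|\le2L$, and then $\sum_i|C_i|^2\le4L^2n$. Inequality (13) holds for every graph, and gives $2Nn\lesssim nL^4$. Hence $c\gtrsim N^{1/4}$. ∎

## 8. Sharpness

**Proof of Proposition 3.** De Caen [7] constructed, for each $r\ge1$, a set of $2^{4r-1}$ unit vectors in dimension $3\cdot2^{2r-1}-1$ with all pairwise inner products $\pm1/(2^r+1)$.

Given a large integer $N$, take the least $r$ with $2^{4r-1}\ge N$ and keep $N$ of these vectors. By a random choice of signs, we may assume that at most half of the pairs have positive inner product. Let $G_N$ be the graph of these pairs, and let $\Gamma$ be the Gram matrix. With $L=2^{r-1}+1\lesssim N^{1/4}$,
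$$K:=A(G_N)+LI=\tfrac12\big(J+(2^r+1)\Gamma\big)\succeq\tfrac12J,\qquad\operatorname{rank}K\le6(L-1)^2.\tag{14}$$

Let $\Pi$ be the orthogonal projection onto the range of $K$. If $B-I$ is the adjacency matrix of a cluster graph, then $B\succeq0$ and $\operatorname{tr}B=N$. So $\langle\Pi,K-B\rangle\ge N(L-1)$, and Cauchy–Schwarz gives $\|K-B\|^2\ge N^2/6$. The diagonal contributes only $N(L-1)^2=O(N^{3/2})$. Hence, for $N$ at least an absolute constant $N_0$,
$$D(G_N)\ge N^2/13,\qquad\lambda(G_N)\lesssim N^{1/4},\qquad\operatorname{sp}(G_N)\le LN/4\lesssim N^{5/4}.$$
Note that $D$ is additive over disjoint unions.

*Surplus.* Take $N=\max(N_0,\lceil4\sqrt\varepsilon\,n\rceil)$ and add $n-N$ isolated vertices to $G_N$. Then $D\ge\varepsilon n^2$ and $\operatorname{sp}\lesssim\varepsilon^{5/8}n^{5/4}$.

*Least eigenvalue.* Take $\lfloor n/N\rfloor$ disjoint copies of $G_N$ with $N=\lceil26\varepsilon n\rceil$, and add isolated vertices. Then $D\ge nN/26\ge\varepsilon n^2$ and $\lambda\lesssim(\varepsilon n)^{1/4}$.

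*Discrepancy.* Let $k=\lfloor1/(4\sqrt\varepsilon)\rfloor\ge2$, and write $n=n_1+\dots+n_k$ with parts as equal as possible. Put $N=n_1+n_2$, so that $4\sqrt\varepsilon\,n\le N\lesssim\sqrt\varepsilon\,n$. Let $F$ be the disjoint union of $G_N$ and cliques of sizes $n_3,\dots,n_k$. Then $D(F)\ge\varepsilon n^2$, so $\overline F$ is $\varepsilon$-far from all Turán graphs. Moreover,
$$2e(F)\le N^2/2+\sum_{j\ge3}n_j^2\le n^2/k+k .$$
Suppose a set $U$ meets $G_N$ in $a$ vertices and the cliques in $a_3,\dots,a_k$ vertices. By (14) and Cauchy–Schwarz,
$$2e_F(U)\ge a^2/2+\sum_{j\ge3}a_j^2-LN-n\ge|U|^2/k-LN-n .$$
It follows that
$$\operatorname{disc}^+(\overline F)\le\max_U\Big(e(F)\frac{|U|^2}{n^2}-e_F(U)\Big)\le\frac{k+LN+n}2\lesssim\varepsilon^{5/8}n^{5/4}+n.\qquad∎$$
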